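\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\title{\bf Sharp uniqueness classes and quantitative stability\\ for Fokker--Planck equations with BV drifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\d{\textup{d}}
\def\eps{\varepsilon}
\def\div{\textup{div}\,}
\def\dist{\textup{dist}}
\def\n{\mathbf{n}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\maketitle

\begin{abstract}
For a drift of class BV or $W^{1,1}$, the continuity equation has at most one bounded solution, while uniqueness is known to fail in $L^q$ for every finite $q$. We find the exact threshold for nonnegative solutions. In dimension $d\geq2$, uniqueness holds under the bound $\mu_t(B(x,r))\leq Cr^dL(r)$ if and only if $\int_0 r^{-1}L(r)^{-(d-1)/d}\,\d r=\infty$. In particular, Ambrosio's theorem extends to densities in $\exp L^\beta$ precisely when $\beta\geq (d-1)/d$. The uniqueness part follows from a stability estimate, which we prove for Fokker--Planck equations with smooth, possibly degenerate, diffusion coefficients.
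\end{abstract}

\section{Introduction}

Let $d\geq 2$, $T>0$ and $\T^d=\R^d/\mathbb Z^d$. Given Borel maps $b:[0,T]\times\T^d\to\R^d$ and $\sigma:[0,T]\times\T^d\to\R^{d\times d_1}$, put $a=\sigma\sigma^\ast$. We study the Fokker--Planck equation
\begin{equation}\label{FPE}
\partial_t\mu_t-\frac12\sum_{ij}\partial_{ij}(\mu_t a_{ij})+\div(\mu_t b)=0
\end{equation}
without any ellipticity assumption. By a \emph{solution} we always mean a narrowly continuous curve $(\mu_t)_{t\in[0,T]}$ of probability measures, with $\int_0^T\!\int|b_t|\,\d\mu_t\d t<\infty$, which satisfies \eqref{FPE} in the sense of distributions. The associated stochastic differential equation is
\begin{equation}\label{SDE}
\d Y_t=\sigma_t(Y_t)\,\d W_t+b_t(Y_t)\,\d t,
\end{equation}
and for $\sigma=0$ we have the continuity equation
\begin{equation}\label{CE}
\partial_t\mu_t+\div(\mu_tb)=0.
\end{equation}

Suppose that $\div b$ is bounded. DiPerna and Lions \cite{DL} proved uniqueness for \eqref{CE} when $b$ is of class $W^{1,p}$ and the density is in $L^q$, with $1/p+1/q\leq1$. Ambrosio \cite{Ambrosio} treated BV drifts and bounded densities. For the corresponding theory of \eqref{FPE} we refer to \cite{LBL,Figalli,Trevisan}, and to \cite{Zhang,Luo} for BV drifts.

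The quantitative theory starts from the logarithmic estimates of Crippa and De Lellis \cite{CDL}. These were turned into stability estimates by Seis \cite{Seis} for \eqref{CE} and by Li and Luo \cite{LiLuo} for \eqref{FPE}; see also \cite{LiMu}. The method uses the maximal inequality, which fails at $p=1$. At this endpoint, \cite[Theorem 2.5]{LiLuo} requires bounded densities, and its rate depends on the equi-integrability of $\nabla b$. Huysmans and Said \cite{HS} obtained an explicit bound of tower type for bounded solutions and BV fields. Bou-Rabee and Cooperman \cite{BRC} recently disproved Bressan's conjecture \cite{Bressan}, so the difficulty at $p=1$ is not an artifact of the method.

For $p>1$, the question of how large the densities may be is now well understood. Modena and Sz\'ekelyhidi \cite{MS} showed that some integrability is needed. For nonnegative solutions, the borderline is the curve
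$$\frac1p+\frac{d-1}{dq}=1.$$
The uniqueness side is due to Bru\`e, Colombo and De Lellis \cite{BCDL}, and the counterexamples to Bru\`e, Colombo and Kumar \cite{BCK}. Signed solutions are considered in \cite{CS}. At $p=1$ this curve gives $q=\infty$, and leaves open everything between $\bigcap_{q<\infty}L^q$ and $L^\infty$. As far as we know, no class of unbounded densities was known to guarantee uniqueness for all divergence-free drifts in BV, or in $W^{1,1}$. The purpose of this paper is to close this gap.

A short computation suggests the answer. Compress a mass $r^d$ to density $L$, so that it fills a cube of side $rL^{-1/d}$. Carrying this cube over the distance $r$ costs about $r(rL^{-1/d})^{d-1}$ in the norm $\|\nabla b\|_{L^1(L^1)}$, that is, $L^{-(d-1)/d}$ per unit mass. To separate trajectories which start at the same point, one must do this at every dyadic scale. If density $L(r)$ is allowed at scale $r$, the total cost is of the order of
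\begin{equation}\label{test}
\int_0^1\frac{\d r}{r\,L(r)^{(d-1)/d}}.
\end{equation}
We prove that uniqueness holds exactly when this integral diverges. The main point is to exclude cheaper mechanisms, since \cite{BRC} shows that the same part of $Db$ can do work at many scales.

As in \cite{LiLuo}, we use the superposition principle to couple two processes. We then leave the logarithmic functional aside, and follow instead the distance from one trajectory to a whole \emph{family} of trajectories. This distance is the radius of a ball which the family avoids. At most scales the ball carries little of $Db$, and incompressibility forces the velocity near its boundary to be almost tangential. Hence the ball cannot grow. The exponent $(d-1)/d$ comes from a maximum principle for BV functions (Lemma \ref{lem-max}), whose error terms are summable over the scales.

Several ingredients are borrowed. Our error terms are a form of De Giorgi's excess. Selecting good scales by a monotone quantity is the principle of quantitative differentiation; see \cite{CKN}, and \cite{BCDJ} for transport equations. The flat averages in Lemma \ref{lem-ball} are in the spirit of the anisotropic kernels of \cite{Bouchut,Ambrosio}. The counterexample adapts the asynchronous motion of cubes from \cite{BCK}, which builds on \cite{Kumar}, and uses rotations of rectangles as in \cite{Depauw}.

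The results are stated in Section 2. Section 3 contains two pointwise estimates for BV functions and the probabilistic tools. Sections 4 and 5 prove the results of Subsections 2.1 and 2.2, in this order.

\section{Main results and applications}

We write $|x-y|$ for the distance on $\T^d$, $B(x,r)$ for open balls, and $W_1$ for the Kantorovich--Wasserstein distance. Functions on $\T^d$ are identified with periodic functions on $\R^d$.

A \emph{gauge} is a nonincreasing function $L:(0,1]\to[1,\infty)$ such that $L(1)=1$ and $r^{1/2}L(r)$ is nondecreasing. Set
$$[\mu]_L=\sup_{t\in[0,T]}\ \sup_{x\in\T^d,\ 0<r\leq1}\frac{\mu_t(B(x,r))}{r^dL(r)},\qquad
\Lambda_L(\delta)=\int_\delta^1\frac{\d r}{r\,L(r)^{(d-1)/d}}.$$
Thus \eqref{test} is $\Lambda_L(0)$. Measures with $[\mu]_L<\infty$ may be singular, but they vanish on $\mathcal H^{d-1}$-negligible sets. A BV function is always identified with its precise representative, which is the pointwise limit of its radial mollifications outside such a set \cite[Theorem 3.78 and Corollary 3.80]{AFP}.

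\subsection{Stability and uniqueness}

Our hypothesis on the coefficients is
\begin{itemize}
\item[$(\mathbf H)$] $b\in L^1(0,T;BV(\T^d,\R^d))$, $\div b\in L^1(0,T;L^\infty(\T^d))$ and $\sigma\in L^\infty(0,T;C^4(\T^d))$.
\end{itemize}

\begin{theorem}\label{thm-stab}
Let $(b^1,\sigma)$ satisfy $(\mathbf H)$, let $b^2$ be a Borel vector field, and let $L$ be a gauge. For $i=1,2$, let $\mu^i$ solve \eqref{FPE} with coefficients $(b^i,\sigma)$, with $[\mu^i]_L<\infty$. Suppose that $\mu^1_0$ has a bounded density and that, for some $\delta\in(0,1)$,
$$W_1(\mu^1_0,\mu^2_0)+\int_0^T\!\!\int_{\T^d}|b^1_t-b^2_t|\,\d\mu^2_t\d t\leq\delta.$$
Then
\begin{equation}\label{stab}
\sup_{t\in[0,T]}W_1(\mu^1_t,\mu^2_t)\leq C\,\Lambda_L(\delta)^{-\gamma}.
\end{equation}
Here $\gamma>0$ depends only on $d$, and $C$ depends only on $d$, $d_1$, $T$, the norms in $(\mathbf H)$, $\|\d\mu^1_0/\d x\|_{L^\infty}$ and $[\mu^1]_L+[\mu^2]_L$.
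\end{theorem}

\begin{corollary}\label{cor-uniq}
Assume $(\mathbf H)$ and $\Lambda_L(0)=\infty$. For every absolutely continuous initial law, \eqref{FPE} has at most one solution with $[\mu]_L<\infty$.
\end{corollary}

\begin{remark}
For bounded densities, \eqref{stab} gives the rate $|\log\delta|^{-\gamma}$. For the borderline growth $L(r)\asymp|\log r|^{d/(d-1)}$, it gives $(\log|\log\delta|)^{-\gamma}$. We make no attempt to optimize $\gamma$. What is sharp is the condition on $L$.
\end{remark}

\subsection{Sharpness and Orlicz classes}

\begin{theorem}\label{thm-counter}
Let $L$ be a gauge with $\Lambda_L(0)<\infty$. There exist a divergence-free field $b\in L^\infty(0,T;W^{1,1}(\T^d,\R^d))$ and a solution $\mu$ of \eqref{CE} such that
$$\mu_0=\d x,\qquad \mu_T\neq\d x,\qquad [\mu]_L<\infty.$$
Since the Lebesgue measure is a stationary solution, uniqueness fails.
\end{theorem}

Together, the two theorems determine which Orlicz spaces $L^\Phi$ are uniqueness classes.

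\begin{corollary}\label{cor-Orlicz}
Let $\Phi:[0,\infty)\to[0,\infty)$ be convex and increasing, with $\Phi(0)=0$, $\Phi(1)=1$ and $s^{-2d}\Phi(s)$ nondecreasing on $[1,\infty)$.
\begin{itemize}
\item[\rm(1)] If $(\mathbf H)$ holds and
\begin{equation}\label{Orlicz}
\int_1^\infty\frac{\log\Phi(s)}{s^{2-1/d}}\,\d s=\infty,
\end{equation}
then a solution of \eqref{FPE} with density in $L^\infty(0,T;L^\Phi)$ is determined by its initial value.
\item[\rm(2)] If the integral converges, this fails for $\sigma=0$ and some divergence-free drift in $L^\infty(0,T;W^{1,1})$.
\end{itemize}
In particular, $\exp L^\beta$ is a uniqueness class if and only if $\beta\geq(d-1)/d$.
\end{corollary}

\begin{remark}
(1) Nonnegative solutions which are bounded in BMO are therefore unique. In the plane, a bound on $\int\exp\sqrt{u_t}\,\d x$ for the density $u_t$ suffices. The threshold is the same for BV and for $W^{1,1}$.

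(2) We do not treat signed solutions. We also ask more of $\sigma$ than \cite[Theorem 2.5]{LiLuo}, where $\sigma$ is only of class $W^{1,2}$. Our proof covers neither extension.
\end{remark}

\section{Preparations}

Below, $C_d,c_d,\kappa$ denote positive constants depending only on $d$, while $C,c$ may also depend on the data listed in Theorem \ref{thm-stab}. All of them may change from line to line.

\subsection{Two pointwise estimates for BV functions}

Let $\rho_k=10^{-k}$, and let $\psi_k$ be the uniform probability density on $B(0,\rho_k)$. For $l<k\leq\infty$, let $\chi_{l,k}$ be the convolution of all $\psi_i$ with $l\leq i<k$. This kernel is radial, vanishes outside $B(0,10\rho_l/9)$, and equals $|B(0,\rho_l)|^{-1}$ on $B(0,8\rho_l/9)$. The kernel $\chi_{l,\infty}$ is smooth. We write $v_l=\chi_{l,\infty}\ast v$, so that $v_l=\chi_{l,k}\ast v_k$.

For a scalar function $v\in BV(\T^d)$, define the excess
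$$e_{l,k}[v]=\chi_{l,k}\ast|\nabla v_k|-|\nabla v_l|\geq0 .$$
Its integral is $\|\nabla v_k\|_{L^1}-\|\nabla v_l\|_{L^1}$. By telescoping, for every integer $h\geq1$,
\begin{equation}\label{telescope}
\sum_l\int_{\T^d}e_{l,l+h}[v]\,\d x\leq h\,|Dv|(\T^d).
\end{equation}
If $\nu$ is a unit vector with $\nu\cdot\nabla v_l(x)=|\nabla v_l(x)|$, then $e_{l,k}[v](x)$ is the value at $x$ of $\chi_{l,k}\ast(|\nabla v_k|-\nu\cdot\nabla v_k)$. Therefore
\begin{equation}\label{excess}
\int_{B(x,8\rho_l/9)}\big(|\nabla v_k|-\nu\cdot\nabla v_k\big)\,\d z\leq|B(0,\rho_l)|\;e_{l,k}[v](x).
\end{equation}

The first estimate says that $v$ exceeds its local averages only where the excess is large.

\begin{lemma}\label{lem-max}
If $v_k(y)\to v(y)$ as $k\to\infty$, then for every $m$,
$$v(y)\leq\sup_{B(y,5\rho_m)}v_m+C_d\sum_{k\geq m}\rho_k^{1-d}\int_{B(y,\rho_k)}e_{k-1,k+2}[v]\,\d z.$$
\end{lemma}

\begin{proof}
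Fix $k\geq m$. Choose $x\in B(y,\rho_k)$ at which $e_{k-1,k+2}[v]$ is at most its mean over this ball, and a unit vector $\nu_k$ with $\nu_k\cdot\nabla v_{k-1}(x)=|\nabla v_{k-1}(x)|$. Let $Z,Z'$ be independent with densities $\psi_k,\psi_{k+1}$, and put $h=4\rho_k\nu_k+Z$. For $y'\in B(y,\rho_k/2)$,
$$v_k(y'+4\rho_k\nu_k)-v_{k+1}(y')=\E\int_0^1h\cdot\nabla v_{k+2}(y'+Z'+sh)\,\d s.$$
For every $\xi\in\R^d$ we have
$$h\cdot\xi\geq4\rho_k\,\nu_k\cdot\xi-\rho_k|\xi|\geq-4\rho_k(|\xi|-\nu_k\cdot\xi).$$
The point $y'+Z'+sh$ lies in $B(x,7\rho_k)$, and its law has density at most $|B(0,\rho_{k+1})|^{-1}$. So \eqref{excess} gives
$$v_{k+1}(y')\leq v_k(y'+4\rho_k\nu_k)+C_d\,\rho_k\,e_{k-1,k+2}[v](x).$$
Now set $y_K=y$ and $y_k=y_{k+1}+4\rho_k\nu_k$ for $k=K-1,\dots,m$. Then $|y_{k+1}-y|\leq4\rho_k/9$, so the last inequality applies with $y'=y_{k+1}$. Also $|y_m-y|<5\rho_m$. Sum over $k$ and let $K\to\infty$.
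\end{proof}

Next let $b\in BV(\T^d,\R^d)$ have bounded divergence. Fix $\theta=10^{-q}$ with an integer $q\geq2$. Fix also a $\theta$-net $\Theta$ of the unit sphere which contains the coordinate vectors and has at most $C_d\theta^{1-d}$ elements. Put
$$E_{l,k}=\sum_{\ell\in\Theta}e_{l,k}[\ell\cdot b],\qquad
I_m(y)=\sum_{k\geq m}\rho_k^{1-d}\int_{B(y,\rho_k)}E_{k-1,k+2}\,\d z.$$
The second estimate bounds the radial velocity near a ball which carries little of $Db$. Its essential feature is the factor $\theta$ in the first term on the right.

\begin{lemma}\label{lem-ball}
Let $R=\rho_j$ and $m=j+3q$, so that $\rho_m=\theta^3R$. Let $x,y\in\R^d$ satisfy $2R\leq|y-x|\leq4R$ and $b_k(y)\to b(y)$. Put $\n=(y-x)/|y-x|$. If $|\xi-\n|\leq\theta$, then
$$|\xi\cdot(b(y)-b_m(x))|\leq C_d\Big(\theta R^{1-d}|Db|(B(x,9R))+I_m(y)+\mathcal R\Big),$$
where
$$\mathcal R=\theta^{-3d-2}\Big(R^{1-d}|Db|\big(B(x,|y-x|-2\theta^2R)\big)+R\,\|\div b\|_{L^\infty}+R\,E_{j-1,m+1}(x)\Big).$$
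\end{lemma}

\begin{proof}
Write $u=b_m-b_m(x)$ and $U=R^{1-d}|Db|(B(x,9R))+\mathcal R$.

\emph{Step 1. Almost monotonicity.} Let $\ell\in\Theta$ and $v=\ell\cdot b$. Choose a unit vector $\nu$ with $\nu\cdot\nabla v_{j-1}(x)=|\nabla v_{j-1}(x)|$. By \eqref{excess}, on $B(x,8R)$ we have
$$|\nabla v_m|-\nu\cdot\nabla v_m\leq\psi_m\ast\big(|\nabla v_{m+1}|-\nu\cdot\nabla v_{m+1}\big)\leq C_d\,\theta^{-3d}E_{j-1,m+1}(x).$$
Suppose $h\cdot\nu\geq\theta|h|/4$. If a vector $g$ satisfies $g\cdot h<0$, then $|g/|g|-\nu|\geq\theta/4$, and so $|g|\leq32\,\theta^{-2}(|g|-\nu\cdot g)$. Integrating along a segment, we obtain
\begin{equation}\label{mono}
v_m(z)\leq v_m(z+h)+C_d\mathcal R\quad\mbox{if }z,\,z+h\in B(x,8R)\mbox{ and }h\cdot\nu\geq\theta|h|/4.
\end{equation}

\emph{Step 2. Bounds on $u$.} Let $z\in B(x,5R)$. By \eqref{mono}, up to an error $C_d\mathcal R$, the value $v_m(z)$ is at least the mean of $v_m$ over $B(z-2R\nu,R)$ and at most its mean over $B(z+2R\nu,R)$. Applying Poincar\'e's inequality on $B(x,8R)$, and letting $\ell$ run over the coordinate vectors, we get
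\begin{equation}\label{sup}
|u|\leq C_dU\quad\mbox{on }B(x,5R).
\end{equation}
On $B'=B(x,|y-x|-3\theta^2R)$ we have $|\nabla b_m|\leq C_d\rho_m^{-d}|Db|(B(x,|y-x|-2\theta^2R))$. Hence
\begin{equation}\label{inner}
|u|\leq C_d\mathcal R\quad\mbox{on }B'.
\end{equation}

\emph{Step 3. Flat averages.} From now on, let $\ell\in\Theta$ satisfy $|\ell-\n|\leq\theta$. Denote by $h_\perp$ the projection of a vector $h$ onto $\ell^\perp$. Let $\omega$ be a smooth probability density on $\ell^\perp$, supported in $\{|\zeta|\leq\theta R\}$, with $\int|\nabla\omega|\leq C_d/(\theta R)$. Take $y'\in B(y,5\rho_m)$ and $\tau\in\R^d$ with $|\tau_\perp|\leq2\theta R$ and $|\tau\cdot\ell|\leq\theta^2R$. Define
$$F(s)=\int_{\ell^\perp}\ell\cdot u(y'+\tau+\zeta-s\ell)\,\omega(\zeta)\,\d\zeta,\qquad0\leq s\leq20\theta^2R.$$
Write $\partial_\ell(\ell\cdot u)=\div u-\textup{div}_\perp u_\perp$ and integrate by parts. By \eqref{sup},
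$$|F'|\leq\|\div b\|_{L^\infty}+C_dU/(\theta R).$$
For $s=20\theta^2R$, the points involved have the form $y+h$, with $|h_\perp|\leq4\theta R$ and $-22\theta^2R\leq h\cdot\ell\leq-18\theta^2R$. Thus $\n\cdot h\leq-13\theta^2R$ and $|h|^2\leq17\theta^2R^2$, so that
$$|y+h-x|\leq|y-x|+\n\cdot h+\frac{|h|^2}{2|y-x|}\leq|y-x|-8\theta^2R.$$
These points lie in $B'$. From \eqref{inner} and the bound on $F'$,
\begin{equation}\label{flux}
|F(0)|\leq C_d(\theta U+\mathcal R).
\end{equation}

\emph{Step 4. Conclusion.} Let $\nu$ be the vector associated with $\ell$ in Step 1, and choose
$$\tau=2\theta R\,\frac{\nu_\perp}{|\nu_\perp|}+\theta^2R\,\textup{sgn}(\nu\cdot\ell)\,\ell,$$
omitting the first term if $\nu_\perp=0$. For $\zeta\in\ell^\perp$ with $|\zeta|\leq\theta R$,
$$(\tau+\zeta)\cdot\nu\geq\theta R|\nu_\perp|+\theta^2R|\nu\cdot\ell|\geq\theta^2R\geq\theta|\tau+\zeta|/4.$$
By \eqref{mono}, $\ell\cdot u(y')\leq F(0)+C_d\mathcal R$. Using $-\tau$ gives the opposite bound. So \eqref{flux} yields $|\ell\cdot u|\leq C_d(\theta U+\mathcal R)$ on $B(y,5\rho_m)$.

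Apply Lemma \ref{lem-max} to $\pm\ell\cdot b$, and with both signs to the coordinates of $b$. This gives
$$|\ell\cdot(b(y)-b_m(x))|\leq C_d(\theta U+\mathcal R+I_m(y)),\qquad|b(y)-b_m(x)|\leq C_d(U+I_m(y)).$$
Since $|\xi-\ell|\leq2\theta$, the lemma follows.
\end{proof}

\subsection{Superposition principle and stochastic flows}

\begin{proposition}[Trevisan {\cite[Theorem 2.5]{Trevisan}}]\label{prop-super}
Let $\sigma$ be bounded and let $\mu$ be a solution of \eqref{FPE}. Then \eqref{SDE} has a weak solution $(Y,W)$, on a filtered space $(\Omega,\mathcal F,(\mathcal F_t),\P)$, such that $Y_t$ has law $\mu_t$ for every $t$.
\end{proposition}

The theorem in \cite{Trevisan} concerns martingale solutions in Euclidean space. The form above follows by embedding $\T^d$ smoothly into $\R^{2d}$ and using the equivalence of martingale and weak solutions.

When a field depends on time, we apply the notation of Subsection 3.1 at each time and often omit the time variable. For $\sigma$ as in $(\mathbf H)$, the equation $\d Z=\sigma_t(Z)\,\d W$ generates a flow $\varphi_{s,t}$ of $C^3$ diffeomorphisms \cite[Chapter 4]{Kunita}. We fix a version of it as a function of $W$.

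\begin{lemma}\label{lem-flow}
Assume $(\mathbf H)$ and let $\theta,p\in(0,1)$.
\begin{itemize}
\item[\rm(1)] There are a partition of $[0,T]$ into $n\leq C(\theta p)^{-\kappa}$ equal intervals and an event $\Omega_1$, determined by $W$, with $\P(\Omega_1^c)\leq p/10$, such that on $\Omega_1$
$$\sup_{\T^d}\big(|\nabla\varphi_{s,t}-\textup{Id}|+|\nabla^2\varphi_{s,t}|\big)\leq\theta^3$$
whenever $t$ belongs to an interval of the partition with left endpoint $s$.
\item[\rm(2)] If $\d Z=\beta_t\,\d t+\sigma_t(Z)\,\d W$, with $\beta$ progressively measurable and a.s.\ integrable, then $\hat Z_t=\varphi_{s,t}^{-1}(Z_t)$ is a.s.\ absolutely continuous, with derivative $\nabla\varphi_{s,t}(\hat Z_t)^{-1}\beta_t$.
\item[\rm(3)] Let $X$ solve \eqref{SDE} with the mollified drift $b_N$, where $X_0$ is $\mathcal F_0$-measurable with a bounded density. There is an event $\Omega_2$ with $\P(\Omega_2^c)\leq p/10$ such that, for all Borel $g\geq0$,
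\begin{equation}\label{density}
\E\Big[\mathbf 1_{\Omega_2}\int_0^Tg(W,t,X_t)\,\d t\Big]\leq\frac Cp\,\E\int_0^T\!\!\int_{\T^d}g(W,t,x)\,\d x\d t .
\end{equation}
The constant $C$ does not depend on $N$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Put $\alpha=2d+2$. On one interval, the Burkholder and Gronwall inequalities bound $\E\sup_t\|\nabla\varphi_{s,t}-\textup{Id}\|_{W^{2,\alpha}}^\alpha$ by $Cn^{-\alpha/2}$. By the Sobolev embedding and a union bound, the required estimate fails with probability at most $Cn^{1-\alpha/2}\theta^{-3\alpha}$.

(2) Solve $\hat Z_t'=\nabla\varphi_{s,t}(\hat Z_t)^{-1}\beta_t$ with $\hat Z_s=Z_s$. By the It\^o--Wentzell formula, $\varphi_{s,t}(\hat Z_t)$ satisfies the same equation as $Z$. The two processes coincide because $\sigma$ is Lipschitz.

(3) We have $X_t=\Psi_t(X_0)$ for a flow of diffeomorphisms $\Psi$ determined by $W$. Liouville's formula reads
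$$\log\det\nabla\Psi_t(X_0)=\int_0^t\div\sigma(X)\cdot\d W+\int_0^t\Big(\div b_N-\frac12\sum_{ijk}\partial_i\sigma_{jk}\partial_j\sigma_{ik}\Big)(X)\,\d s.$$
Hence $\E\sup_t(\det\nabla\Psi_t(X_0))^{-1}\leq C$. Take $\Omega_2=\{\inf_t\det\nabla\Psi_t(X_0)\geq cp\}$. Since $X_0$ is independent of $W$, \eqref{density} follows by conditioning on $W$ and changing variables.
\end{proof}

\section{Proofs of results in Section 2.1}

\subsection{The main estimate}

\begin{proposition}\label{prop-main}
Assume $(\mathbf H)$ and let $\delta\in(0,1)$. Let $Y$ solve \eqref{SDE} with a drift $b'$, and suppose that its marginal laws satisfy $[\mu]_L<\infty$. Let $X$ be as in Lemma \ref{lem-flow}(3), driven by the same Brownian motion, with $\rho_N\leq\delta$. Suppose that
$$\E|X_0-Y_0|+\int_0^T\!\!\int_{\T^d}|b_t-b'_t|\,\d\mu_t\d t\leq\delta.$$
There are constants $C$ and $\kappa=\kappa(d)$ such that, if $\eps\in(0,1)$ and $\Lambda_L(\delta)\geq C\eps^{-\kappa}$, then
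$$\P(|X_t-Y_t|>\eps)\leq\eps\quad\mbox{for all }t\in[0,T].$$
\end{proposition}

\begin{proof}
Suppose that the conclusion fails at a time $t_0$. Covering $\T^d$ by balls of radius $\eps/4$, we find a point $x_0$ such that the event
$$\Omega_0=\{X_{t_0}\in B(x_0,\eps/4),\ Y_{t_0}\notin B(x_0,3\eps/4)\}$$
has probability at least $p=c_d\eps^{d+1}$.

We choose the parameters in the following order. First, $\theta=10^{-q}$ lies between $c_0p^2/10$ and $c_0p^2$, where $c_0$ is a small constant depending only on the data. Then $n,\Omega_1,\Omega_2$ are given by Lemma \ref{lem-flow}. Finally,
$$J=2n+\theta^{-3d-3},\qquad\eta=\frac{p\,\theta^3}{30J}.$$
Note that $\theta^{-1}$, $J$ and $\eta^{-1}$ are all bounded by $C\eps^{-\kappa}$.

\emph{Step 1. Splitting the potential $I_m$.} Write $L_k=L(\rho_k)$, so that $L_k\leq L_{k+1}\leq10^{1/2}L_k$. For $j\geq0$, let $k(j)$ be the least $k\geq j$ with $10^{d(k-j)}\geq L_k$, and put
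$$w_j=10^{-(d-1)(k(j)-j)}\leq1.$$
The definition gives
$$k(0)=0,\qquad k(j)+1\leq k(j+1)\leq k(j)+2,\qquad w_j\geq c_dL_{k(j)}^{-(d-1)/d}.$$
Since $k(j)\geq j$, it follows that
\begin{equation}\label{weights}
\sum_{j\geq0:\ \rho_j\geq\delta}w_j\geq c_d\,\Lambda_L(\delta).
\end{equation}

For $j\geq2$ we always write $R=\rho_j$ and $m=j+3q$. Define
\begin{align*}
\beta_j(t,y)&=\sum_{k>k(j)}\rho_k^{1-d}\int_{B(y,\rho_k)}E_{k-1,k+2}\,\d z,\\
G_j(t,x)&=\sum_{m\leq k\leq k(j)}\rho_k^{1-d}\int_{B(x,5R)}E_{k-1,k+2}\,\d z+\theta^{-3d-2}R\,E_{j-1,m+1}(x).
\end{align*}
For $|y-x|\leq4R$ we then have
\begin{equation}\label{split}
I_m(y)+\theta^{-3d-2}R\,E_{j-1,m+1}(x)\leq\beta_j(t,y)+G_j(t,x).
\end{equation}
The fine scales will be integrated along $Y$, and the coarse scales along $X$. Accordingly, set
$$D_j=\frac1R\int_0^T\Big(\int\beta_j\,\d\mu_t+\int G_j\,\d x\Big)\d t,\qquad\alpha_k=\|E_{k-1,k+2}\|_{L^1(L^1)}.$$
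By Fubini's theorem, the term $k>k(j)$ contributes to $D_j$ at most
$$[\mu]_L\,10^{-(k-j)}L_k\,\alpha_k\leq[\mu]_L\,w_j^{-1}10^{-(k-k(j))/2}\alpha_k.$$
The term $k\leq k(j)$ contributes at most
$$C_d\,10^{(d-1)(k-j)}\alpha_k\leq C_d\,w_j^{-1}10^{-(k(j)-k)}\alpha_k.$$
The map $j\mapsto k(j)$ is injective. Summing the geometric series and using \eqref{telescope}, we obtain
\begin{equation}\label{sumD}
\sum_{j\geq2}w_jD_j\leq C\sum_k\alpha_k+\theta^{-3d-2}\sum_j\|E_{j-1,j+3q+1}\|_{L^1(L^1)}\leq C\theta^{-\kappa}.
\end{equation}

\emph{Step 2. Choice of scales.} Call $j$ \emph{good} if $\delta/\eta\leq\rho_j\leq\eps/100$ and $D_j\leq\eta$. By \eqref{weights} and \eqref{sumD}, the sum of $w_j$ over the good indices is at least
$$c_d\Lambda_L(\delta)-C_d\log\frac1{\eps\eta}-\frac{C\theta^{-\kappa}}\eta.$$
If the constants in the assumption $\Lambda_L(\delta)\geq C\eps^{-\kappa}$ are large enough, this exceeds $(2q+1)J$. As $w_j\leq1$, there is a set $\mathcal J$ of $J$ good indices whose mutual distances are at least $2q+1$.

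\emph{Step 3. The family of trajectories.} For $j\in\mathcal J$ and a path $y$, put
$$A^j_t(y)=\int_0^t\big(\beta_j(s,y_s)+|b_s-b'_s|(y_s)\big)\,\d s.$$
Then $\E A^j_T(Y)\leq2\eta\rho_j$. By Markov's inequality and the choice of $\eta$, the following hold outside an event of probability at most $p/10$:
\begin{gather}
A^j_T(Y)\leq\theta^3\rho_j\quad\mbox{for all }j\in\mathcal J,\label{Abound}\\
|X_0-Y_0|\leq\min_{j\in\mathcal J}\rho_j.\label{start}
\end{gather}

Consider the set of pairs of paths $(w,y)$ which satisfy \eqref{Abound} and $y_{t_0}\notin B(x_0,3\eps/4)$, and which have the following two almost sure properties of $(W,Y)$:
\begin{itemize}
\item for a.e.\ $t$, the mollifications of $b_t$ converge to $b_t$ at $y_t$;
\item Lemma \ref{lem-flow}(2) holds on each interval of the partition.
\end{itemize}
By Lusin's theorem, after losing at most $p/10$ of probability, we can pass to a compact subset $\mathcal K$ on which the maps $y\mapsto A^j(y)\in C([0,T])$ are continuous. Let $\Omega_\ast$ be the part of $\Omega_0\cap\Omega_1\cap\Omega_2$ on which $(W,Y)\in\mathcal K$, \eqref{start} holds, and Lemma \ref{lem-flow}(2) holds for $X$. Then $\P(\Omega_\ast)\geq p/2$.

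Define
$$\mathcal K_W=\{y:(W,y)\in\mathcal K\},\qquad S_t=\{y_t:y\in\mathcal K_W\},\qquad f(t)=\dist(X_t,S_t).$$
The function $(W,t,z)\mapsto\dist(z,S_t)$ is lower semicontinuous, hence Borel. On $\Omega_\ast$ the function $f$ is continuous, $f(0)\leq\min_{\mathcal J}\rho_j$ and $f(t_0)\geq\eps/2$. So for each $j\in\mathcal J$ there is an interval $[t_j',t_j'']$ such that
$$f(t_j')=2R,\qquad f(t_j'')=3R,\qquad 2R\leq f\leq3R\ \mbox{ on }[t_j',t_j''].$$
These intervals are disjoint. Hence at least $J-n\geq J/2$ of them are contained in a single interval of the partition.

\emph{Step 4. The cost of crossing one scale.} Introduce the shells
$$Z_j(t)=\{z:\theta^2R\leq\dist(z,S_t)\leq6R\},\qquad j\in\mathcal J.$$
They are determined by $W$, and they are pairwise disjoint by the spacing of $\mathcal J$. Set
\begin{align*}
g_j(t)={}&\theta R^{1-d}|Db_t|(B(X_t,9R))+|b_N-b_m|(X_t)+\theta R\,|b_N(X_t)|+G_j(t,X_t)\\
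&+\theta^{-3d-2}\Big(R^{1-d}|Db_t|\big(B(X_t,3R)\cap Z_j(t)\big)+R\,\|\div b_t\|_{L^\infty}\Big)
\end{align*}
and
$$H_j=\frac1R\int_0^T\mathbf 1_{\{2R\leq f(t)\leq3R\}}\,g_j(t)\,\d t.$$
We claim that, on $\Omega_\ast$, $H_j\geq c_d$ whenever $[t'_j,t''_j]$ lies in one interval of the partition. We may assume $H_j<\infty$.

Let $s$ be the left endpoint of that interval of the partition, and write $\hat z_t=\varphi_{s,t}^{-1}(z_t)$ for any path $z$. With a dimensional constant $C_1$ specified below, put
$$F(t)=\min_{y\in\mathcal K_W}\big(|\hat y_t-\hat X_t|-C_1A^j_t(y)\big),\qquad t\in[t'_j,t''_j].$$
This function is continuous. By Lemma \ref{lem-flow}(1) and \eqref{Abound}, $|F-f|\leq C_d\theta^3R$. As $c_0$ is small,
\begin{equation}\label{increase}
F(t''_j)-F(t'_j)\geq R/2.
\end{equation}

Fix $t_\ast\in[t'_j,t''_j)$ and a minimizer $y$ at time $t_\ast$. For $t\geq t_\ast$ close to $t_\ast$,
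$$f(t)\leq|y_t-X_t|\leq f(t)+\theta^2R,$$
and therefore
\begin{equation}\label{empty}
B(X_t,|y_t-X_t|-2\theta^2R)\subset B(X_t,3R)\cap Z_j(t).
\end{equation}
By Lemma \ref{lem-flow}(1) and (2), for almost all these $t$,
$$\frac{\d}{\d t}|\hat y_t-\hat X_t|\leq\xi_t\cdot\big(b'(y_t)-b_N(X_t)\big)+C_d\theta^3R\,|b_N(X_t)|,$$
where
$$\xi_t=\big(\nabla\varphi_{s,t}(\hat y_t)^{-1}\big)^\ast\frac{\hat y_t-\hat X_t}{|\hat y_t-\hat X_t|}.$$
The vector $\xi_t$ is within $C_d\theta^3\leq\theta$ of $(y_t-X_t)/|y_t-X_t|$. Combining Lemma \ref{lem-ball} with \eqref{split} and \eqref{empty}, we find a dimensional constant $C_1$ such that
$$\frac{\d}{\d t}|\hat y_t-\hat X_t|\leq C_1\Big(g_j(t)+\frac{\d}{\d t}A^j_t(y)\Big).$$
Using $y$ as a competitor at time $t$ gives $F(t)\leq F(t_\ast)+C_1\int_{t_\ast}^tg_j$ for $t\geq t_\ast$ close to $t_\ast$. Since $t_\ast$ is arbitrary, the continuous function $F(t)-C_1\int_{t'_j}^tg_j$ is nonincreasing. Now \eqref{increase} proves the claim. Together with Step 3, it yields
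\begin{equation}\label{lower}
\E\Big[\mathbf 1_{\Omega_\ast}\sum_{j\in\mathcal J}H_j\Big]\geq c_d\,pJ.
\end{equation}

\emph{Step 5. The total cost.} We bound the same expectation from above by means of \eqref{density}. Since $\rho_m\geq\theta^3\delta/\eta\geq\rho_N$, we have $\|b_N-b_m\|_{L^1(L^1)}\leq C\theta^3R$. Hence the first line of $g_j$ contributes at most $C(\theta+\eta)/p$ for each $j$.

For the shells, \eqref{density}, Fubini's theorem and disjointness give
$$\sum_{j\in\mathcal J}\E\Big[\mathbf 1_{\Omega_2}\int_0^TR^{-d}|Db_t|\big(B(X_t,3R)\cap Z_j(t)\big)\d t\Big]\leq\frac Cp\,\E\int_0^T\sum_{j\in\mathcal J}|Db_t|(Z_j(t))\,\d t\leq\frac Cp.$$
The sets of times $\{2\rho_j\leq f\leq3\rho_j\}$ are disjoint too, so the divergence terms add up to at most $C\theta^{-3d-2}$. Therefore
$$\E\Big[\mathbf 1_{\Omega_\ast}\sum_{j\in\mathcal J}H_j\Big]\leq\frac Cp\big(J\theta+J\eta+\theta^{-3d-2}\big)\leq\frac{C\theta}p\,J\leq Cc_0\,pJ,$$
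with $C$ independent of $c_0$. For small $c_0$ this contradicts \eqref{lower}.
\end{proof}

\subsection{Proofs of Theorem \ref{thm-stab} and Corollary \ref{cor-uniq}}

\begin{proof}[Proof of Theorem \ref{thm-stab}]
Fix $i\in\{1,2\}$ and represent $\mu^i$ by a process $Y$, using Proposition \ref{prop-super}. After enlarging $\mathcal F_0$ by an independent random variable, choose $X_0$ with law $\mu^1_0$ and $\E|X_0-Y_0|=W_1(\mu^1_0,\mu^i_0)$. Let $X$ solve \eqref{SDE} with drift $b^1_N$, where $\rho_N\leq\delta$. The law $\lambda_t$ of $X_t$ does not depend on $i$.

Apply Proposition \ref{prop-main} with $b=b^1$, $b'=b^i$ and $\eps=(C/\Lambda_L(\delta))^{1/\kappa}$. It gives $W_1(\lambda_t,\mu^i_t)\leq(1+\sqrt d)\,\eps$; if $\eps\geq1$, this bound is trivial. The triangle inequality yields \eqref{stab} with $\gamma=1/\kappa$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-uniq}]
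If the initial density $u_0$ is bounded, let $\delta\to0$ in \eqref{stab}. In general, represent two solutions by processes $Y^1,Y^2$, and condition each on the event $\{u_0(Y^i_0)\leq K\}$, for large $K$. The conditioned marginals solve \eqref{FPE}, have finite $[\,\cdot\,]_L$, and share a bounded initial density. So they coincide. Let $K\to\infty$.
\end{proof}

\section{Proofs of results in Section 2.2}

Let $Q$ be a cube of side $z$, or the union of two such cubes with a common face. A \emph{half-turn} of $Q$ is a symmetry of $Q$ which reverses two coordinates and fixes the others. In the second case, the long direction must be one of the two reversed coordinates.

\begin{lemma}\label{lem-turn}
For every half-turn $\iota$ of $Q$ and every $\tau>0$, there is a divergence-free Lipschitz field $v$, supported in $Q$, such that
$$|v|\leq C_dz,\qquad\int|\nabla v|\,\d x\leq C_dz^d,$$
and whose time-one map equals $\iota$ on $Q$ outside a set of measure at most $\tau$.
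\end{lemma}

\begin{proof}
After rescaling the coordinates, $Q=[-1,1]^d$ and $\iota$ reverses $x_1,x_2$. Let $H=(x_1^{2l}+x_2^{2l})^{1/l}$, with $l$ a large integer. This function is convex, of class $C^{1,1}$, and its gradient is bounded on $[-1,1]^2$ uniformly in $l$. Hence $\int_{[-1,1]^2}|\nabla^2H|$ is bounded uniformly in $l$.

Since $H$ is even and homogeneous of degree two, all nonconstant orbits of $\nabla^\perp H$ have the period $P=|\{H\leq1\}|\leq4$, and the flow at time $P/2$ is $-\textup{Id}$. Take
$$v=\frac P2\,\chi(H)\,\zeta(x_3,\dots,x_d)\,(\nabla^\perp H,0).$$
Here $\chi$ decreases from $1$ to $0$ in a short interval ending at $1$. The cutoff $\zeta$ equals $1$ outside a thin neighborhood of the boundary of $[-1,1]^{d-2}$, vanishes on that boundary, and satisfies $\int|\nabla\zeta|\leq C_d$. The bounds on $v$ do not depend on $l$ or on the widths of the cutoffs, and the exceptional set can be made arbitrarily small.
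\end{proof}

A half-turn of two adjacent cubes, followed by a half-turn of each of them in the same coordinates, exchanges the cubes by translations. Consequently, $2^d$ cells in a cubical grid with $K$ cells on each side can be translated to any $2^d$ prescribed distinct cells by at most $C_dK$ half-turns inside the grid.

\begin{proof}[Proof of Theorem \ref{thm-counter}]
We first work on the time interval $[0,1]$. Put
$$n_k=2+2\Big\lfloor\frac{\log_2L(2^{-k})}{2d}\Big\rfloor,\qquad k\geq0.$$
Then $n_0=2$, $n_{k+1}-n_k\in\{0,2\}$ and $n_k\leq2+k/(2d)$. Moreover,
\begin{equation}\label{nk}
L(2^{-k})\leq2^{dn_k}\leq4^dL(2^{-k}),\qquad\sum_k2^{-(d-1)n_k}<\infty,
\end{equation}
where the series converges because $\Lambda_L(0)<\infty$.

\emph{Step 1. The schedule.} A \emph{packet of type} $(k,n)$ is a dyadic cube of side $2^{-k-n}$ carrying the density $2^{dn}$. Its mass is $2^{-dk}$, and we call $k$ its generation. Its $2^d$ dyadic children are packets of type $(k+1,n)$.

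For $n\leq n_k$ we define an operation $\mathcal C(k,n)$ on such a packet $Q$. Its net effect is the homothety, centered at the lowest corner of $Q$, which turns $Q$ into a packet $Q'$ of type $(k,n_k)$. If $n=n_k$, the operation is idle. Otherwise, divide its time interval into three equal parts.
\begin{itemize}
\item[(i)] Apply $\mathcal C(k+1,n)$ to the children of $Q$, one after another. Then $Q$ contains only $2^d$ packets of side $z=2^{-k-1-n_{k+1}}$.
\item[(ii)] By half-turns inside $Q$, translate each of these packets to the lowest corner of the corresponding child of $Q'$. We call this a \emph{move} of generation $k$.
\item[(iii)] Run $\mathcal C(k+1,n_k)$ backwards in the children of $Q'$, one after another, so that the packets fill these children.
\end{itemize}
The three net effects compose to the required homothety. Running an operation backwards means making its half-turns in the opposite order.

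We apply $\mathcal C(0,0)$ to the unit cube. The recursion does not terminate, but the operations of generation $k$ occupy total time at most $(2/3)^k$. So the moves and the idle intervals fill $[0,1]$ up to a negligible set. Define $b$ by running a field from Lemma \ref{lem-turn} for each half-turn, and put $b=0$ at all other times. The tolerances $\tau$ are chosen in Step 3.

\emph{Step 2. The cost.} Follow one particle. Each non-idle operation of type $(k,n)$ in which it takes part contains, for this particle, one operation of type $(k+1,n)$. If $n_{k+1}>n_k$, it also contains one of type $(k+1,n_k)$. By induction, the particle takes part in one operation of type $(k,0)$, and in $2^{n/2-1}$ operations of type $(k,n)$ for each even $n$ with $2\leq n<n_k$. This makes $2^{n_k/2-1}$ non-idle operations of generation $k$.

There are thus at most $2^{dk+n/2}$ non-idle operations of type $(k,n)$ altogether. The move of each consists of at most $C_d2^{-k-n}/z$ half-turns, so it costs at most
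$$C_d\,2^{-k-n}z^{d-1}\leq C_d\,2^{-dk-n-(d-1)n_k}.$$
By \eqref{nk},
$$\int_0^1\|b_t\|_{W^{1,1}}\,\d t\leq C_d\sum_k2^{-(d-1)n_k}\sum_n2^{-n/2}<\infty.$$

\emph{Step 3. The trajectories.} Let $x$ have no dyadic rational coordinate. Composing the exact homotheties and half-turns defines a position $\gamma_t(x)$ at the beginning and at the end of every operation and every half-turn. At these times, the image of the Lebesgue measure under $\gamma_t$ is the current configuration of packets, which has a bounded density.

There are countably many half-turns. We can therefore choose the tolerances so small that the set $G$ of those $x$ which avoid the exceptional set at the start of every half-turn satisfies $|G|\geq1/2$. For $x\in G$, extend $\gamma_t(x)$ over the moves and the idle intervals by the flow of $b$. During an operation of generation $k$, the position varies by at most $\sqrt d\,2^{-k}$. Hence $\gamma_t(x)$ extends continuously to $[0,1]$.

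A move of generation $k$ adds at most $C_d2^{-k}$ to the length of this curve, so
$$\int_0^1|b_t(\gamma_t(x))|\,\d t\leq C_d\sum_k2^{n_k/2-k}<\infty.$$
Outside the operations of generation $K$, the curve solves $\dot\gamma=b(\gamma)$ on finitely many intervals. Its oscillations during the operations of generation $K$ add up to at most $\sqrt d\,2^{n_K/2-K}$, which tends to zero. It follows that
$$\gamma_t(x)=x+\int_0^tb_s(\gamma_s(x))\,\d s,\qquad x\in G,\ t\in[0,1].$$

Thus $\lambda_t=(\gamma_t)_\#(\mathbf 1_G\,\d x)$ satisfies \eqref{CE}. By mollifying $b$ and taking a weak limit, we also obtain a curve $\lambda'_t$ which satisfies \eqref{CE}, starts from $\mathbf 1_{G^c}\,\d x$, and has densities between $0$ and $1$. Put $\mu_t=\lambda_t+\lambda'_t$. Then $\mu_0=\d x$, while $\mu_1$ gives mass at least $1/2$ to a cube of side $1/4$.

\emph{Step 4. The size of the density.} At the start of any half-turn or idle interval, the configuration contains at most $2^d$ packets of each generation $i$, with densities at most $2^{dn_i}$. This configuration dominates $\lambda_t$. During a half-turn, the density is only rearranged by a measure preserving map. Hence, for a.e.\ $t$, the density of $\lambda_t$ is a sum $\sum_iu^{(i)}$ of nonnegative functions carried by disjoint sets, with
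\begin{equation}\label{layers}
u^{(i)}\leq2^{dn_i},\qquad\int u^{(i)}\,\d x\leq2^{d-di}.
\end{equation}
If $2^{-k-1}<r\leq2^{-k}$, then by \eqref{nk}
$$\lambda_t(B(x,r))\leq2^{dn_k}|B(x,r)|+\sum_{i>k}2^{d-di}\leq C_d\,r^dL(r).$$
By narrow continuity this holds for every $t$, so $[\mu]_L<\infty$.

Finally, use $c\int_0^t(1+\|b_s\|_{W^{1,1}})\,\d s$ as the new time variable, with $c$ chosen so that it ranges over $[0,T]$. The reparametrized field belongs to $L^\infty(0,T;W^{1,1})$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-Orlicz}]
By the assumptions on $\Phi$, the function $L(r)=\Phi^{-1}(r^{-d})$ is a gauge. The substitution $s=L(r)$ and Fubini's theorem give
$$\Lambda_L(0)=\frac1d\int_1^\infty s^{-(d-1)/d}\,\d\log\Phi(s)=\frac{d-1}{d^2}\int_1^\infty\frac{\log\Phi(s)}{s^{2-1/d}}\,\d s.$$
If the densities are bounded in $L^\Phi$, Jensen's inequality on balls shows that $[\mu]_L<\infty$. So (1) follows from Corollary \ref{cor-uniq}.

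For (2), take the solution constructed above for this gauge. Since $\Phi(s)/s$ is nondecreasing, \eqref{nk} and \eqref{layers} give
$$\int\Phi\Big(4^{-d}\sum_iu^{(i)}\Big)\d x\leq\sum_i2^{d-di}\,\frac{\Phi(L(2^{-i}))}{2^{dn_i}}=2^d\sum_i2^{-dn_i}<\infty.$$
As $\lambda'_t\leq\d x$, the density of $\mu$ belongs to $L^\infty(0,T;L^\Phi)$.

For the last assertion, let $\Phi(s)$ be the normalized multiple of $\sum_{i\geq2d/\beta}s^{\beta i}/i!$. Then $L^\Phi=\exp L^\beta$ and $\log\Phi(s)\sim s^\beta$ at infinity. So \eqref{Orlicz} holds exactly when $\beta\geq1-1/d$.
\end{proof}

\end{document}
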